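\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}

\begin{document}

\title[On the rolling direction of prestrained plates]{On the edge energy and the rolling direction of prestrained thin elastic plates}
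\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A thin plate made of prestrained layers rolls up into a cylinder. If the prestrain is equibiaxial, Kirchhoff's theory gives the same energy to every rolling direction, whereas real plates prefer some of them. Starting from three-dimensional nonlinear elasticity, we compute by $\Gamma$-convergence the next term in the expansion of the energy with respect to the thickness $h$, for an arbitrary layered prestrain and a piecewise smooth planform. This term has relative order $\sqrt h$ and is an explicit multiple of the boundary integral of the normal curvature to the power $3/2$. It selects the rolling direction of global minimizers, and each of its strict local minimizers produces stable states of the three-dimensional body. In particular a thin equibiaxially prestrained rectangle curls along its long side, while curling along the short side is metastable for every aspect ratio.
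\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two bonded elastic layers of different natural size bend without any applied load. For narrow strips this effect was quantified by Timoshenko \cite{T}. For plates, its ansatz-free description rests on the rigidity estimate of Friesecke, James and M\"uller \cite{FJM,FJM1}. With this tool Schmidt \cite{S1,S2} derived a Kirchhoff theory of prestrained multilayers from three-dimensional elasticity and showed that its minimizers are cylinders. The numerical treatment of this theory is studied in \cite{BBN}, weaker prestrains in \cite{BS}, and narrow ribbons in \cite{FHMP,MaMo,Sh}.\\

In the most common situation the material is isotropic and the mismatch, caused by heating, swelling or epitaxy, is the same in all in-plane directions. The Kirchhoff energy then has a whole circle of minimizers: the radius of the cylinder is determined, but its axis is arbitrary, whatever the shape of the plate. Experiments show instead that the shape matters \cite{ABS,Chun,PSNH}. A rectangle prefers to curl along its long side into a ``spiral'' rather than along its short side into a ``cigar''.

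Alben, Balakrisnan and Smela \cite{ABS} attributed this preference to doubly curved regions along the curled edges, on the basis of simulations and an approximate analysis; other planforms are simulated in \cite{A}. Such boundary layers, of width $\sqrt h$, go back to Lamb \cite{La} and to Fung and Wittrick \cite{FW}. Their contribution to the energy of a non-Euclidean plate was computed formally by Efrati, Sharon and Kupferman \cite{ESK}. These calculations start from a plate model and postulate a layer which varies slowly along the edge. As far as we know, the corresponding lower bound has remained open, and with it the question of which rolling direction is selected by three-dimensional elasticity. The purpose of this paper is to answer this question, for global as well as for local minimizers.\\

Let us describe the setting. The plate has mid-surface $\omega\subset\R^2$ and thickness of order $h$. After rescaling the transversal variable $t$ to a fixed interval $J$, its energy in the bending scale is
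\[
E_h(y)=\frac1{h^2}\int_{\omega\times J}Y(t)\,W(\nabla_hy\,A_h)\dd x\dd t,\qquad A_h=I+hB(t)+O(h^2).
\]
Here $W$ is an isotropic density with shear modulus $\mu$ and Poisson ratio $\nu\in[0,\frac12)$, while $Y$ and $B$ are the relative stiffness and the prestrain of the layers. Both $Y$ and $B$ may be discontinuous, and $W$ may blow up as the determinant tends to zero. The prestrain enters through a symmetric $2\times2$ matrix $K$, the spontaneous bending moment \eqref{defK}. We call $\sigma\in[-1,1]$ the ratio of its eigenvalues, so that $\sigma=1$ in the equibiaxial case. The Kirchhoff energy has minimum $W_0|\omega|$, attained by the cylinders whose second fundamental form lies in an explicit set $\cM$. In Theorem \ref{main} we prove that $(E_h-W_0|\omega|)/\sqrt h$ $\Gamma$-converges to a functional which is finite only on these cylinders, where it equals the \emph{edge energy}
\begin{equation}\label{edge}
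\cF(M)=-\gamma\int_{\partial\omega}|M\tau\cdot\tau|^{3/2}\dd\cH^1,\qquad
\gamma=\frac{\mu}{12(1-\nu)}\,\frac{(\sigma-\nu)^2}{(3(1-\nu^2))^{1/4}}.
\end{equation}
In this formula $M\in\cM$ and $\tau$ is the unit tangent of $\partial\omega$. This is an asymptotic development in the sense of \cite{AB}. It gives
\[
\inf E_h=W_0|\omega|+\sqrt h\,\min_{\cM}\cF+o(\sqrt h).
\]
In the equibiaxial case it shows that minimizers curl along a unit vector $a$ which maximizes $\int_{\partial\omega}|a\cdot\tau|^3\dd\cH^1$.\\

Our strategy is modeled on the work of Cicalese, Ruf and Solombrino \cite{CRS} on prestrained rods. They observe that, for an energy with quadratic structure, convergence of the energies turns weak convergence into strong convergence, and they then transfer strict local minimizers of the $\Gamma$-limit to the three-dimensional body by the method of Kohn and Sternberg \cite{KS}. We use both steps. For equibiaxial plates the second one cannot be applied to the Kirchhoff energy, whose minimizers are not isolated. We apply it to $\cF$ instead (Theorem \ref{local}).

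The first step is what makes the order $\sqrt h$ accessible. Replacing a deformation by its average over a length $\e$ produces errors of order $h/\e$, while the boundary layer is resolved only if $\e\ll\sqrt h$. Strong convergence of the three-dimensional strains (Proposition \ref{compact}) improves the errors to $o(h/\e)$, which leaves just enough room to choose $\e$. The remaining nonlinear errors are absorbed by an a priori estimate (Proposition \ref{apriori}).

The resulting two-dimensional energy is bounded from below by duality, with a multiplier for the Gauss equation. Constant multipliers of this kind are familiar from the theory of ribbons \cite{FHMP}. Here the optimal multiplier oscillates across the layer, and for $|\sigma|$ close to $1$ it leaves the range in which the integrand is convex. Wrinkling of the edge could therefore lower the energy. We exclude this in Lemma \ref{stable} by means of the Beurling transform and of subharmonicity. The lemma is similar in spirit to the mean Hadamard inequalities of Bevan, Kru\v z\'ik and Valdman \cite{BKV}.\\

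In the final section we evaluate $\cF$ for some planforms. We prove that the spiral is the ground state of a thin rectangle, that the cigar is a local minimizer for every aspect ratio, and that a regular $2n$-gon has at least $n$ stable states.

\section{Notation and description of the model}

We denote by $\check A$ the upper left $2\times2$ block of $A\in\mathbb M^{3\times3}$, and by $a^\perp$ the rotation of $a\in\R^2$ by $\pi/2$. The symbols $\nabla$ and $D^2$ refer to the in-plane variable $x\in\R^2$. We set $S(F)=\sqrt{F^TF}-I$, so that
\begin{equation}\label{biot}
|S(F)|\le\dist(F,SO(3)),\qquad |S(F)-\sym(F-I)|\le C|F-I|^2
\end{equation}
for all $F\in\mathbb M^{3\times3}$. The first inequality is an equality if $\det F>0$. The positive constants $c,C$ never depend on $h$.

The Hessian of a map into $\R^3$ is a triple $Z=(Z_1,Z_2,Z_3)$ of symmetric $2\times2$ matrices. Linear maps act on triples componentwise, and quadratic forms are summed over the components; for instance $\det Z=\sum_i\det Z_i$. For $n\in\R^3$ we write $n\otimes M=(n_iM)_i$ and $n\cdot Z=\sum_in_iZ_i$.

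We identify $\R^2$ with $\mathbb C$ and use the Wirtinger derivatives $\partial,\bar\partial$. The Beurling transform $\cB$ is the Fourier multiplier of modulus one such that $\bar\partial\cB=\partial$. It is an isometry of $L^2(\R^2)$ and of $W^{1,2}(\R^2)$.

\subsection{Prestrained multilayers}
Let $\omega\subset\R^2$ be a bounded connected Lipschitz open set whose boundary consists of finitely many $C^\infty$ arcs. We set
\[
r(x)=\dist(x,\R^2\setminus\omega),\qquad \omega_\e=\{r>\e\},\qquad \ell=\sqrt h,\qquad \Lambda=e^{-r/\ell}.
\]
The trace inequality in local graph coordinates gives $\int_\omega\Lambda|v|\le C\ell\|v\|_{W^{1,1}(\omega)}$. Applying it to $|v|^2$ and using the embedding of $W^{1,4/3}$ in $L^4$, we get
\begin{equation}\label{strip}
\int_\omega\Lambda|v|^2\dd x\le C\ell\min\bigl\{\|v\|_{L^2(\omega)}\|v\|_{W^{1,2}(\omega)},\ \|v\|^2_{W^{1,4/3}(\omega)}\bigr\}.
\end{equation}

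Let $J$ be a bounded open interval and $\Omega=\omega\times J$. The stiffness $Y:J\to\R$ is measurable and lies between two positive constants. After an affine change of $t$ and a rescaling of $h$ and $W$, we may assume that
\begin{equation}\label{moments}
\int_JY\dd t=1,\qquad\int_JtY\dd t=0,\qquad\int_Jt^2Y\dd t=\frac1{12}.
\end{equation}
A homogeneous plate of thickness $h$ corresponds to $J=(-\frac12,\frac12)$ and $Y=1$. The prestrain $A_h\in L^\infty(J,\mathbb M^{3\times3})$ satisfies
\[
\|A_h-I-hB\|_\infty\le Ch^2\quad\text{for some }B\in L^\infty(J,\mathbb M^{3\times3}_{sym}).
\]
The density $W:\mathbb M^{3\times3}\to[0,+\infty]$ is a Borel function such that
\begin{itemize}
\item[(i)] $W(RF)=W(FR)=W(F)$ for all $R\in SO(3)$;
\item[(ii)] $W(I)=0$ and $W(F)\ge c\dist^2(F,SO(3))$;
\item[(iii)] $W$ is of class $C^3$ near $SO(3)$;
\item[(iv)] $Q_3(F):=D^2W(I)[F,F]=2\mu|\sym F|^2+\lambda(\tr F)^2$ with $\lambda\ge0$.
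\end{itemize}
Thus all layers have the same Poisson ratio $\nu=\lambda/(2\lambda+2\mu)\in[0,\frac12)$. For $y\in W^{1,2}(\Omega,\R^3)$ we put $\nabla_hy=(\partial_1y|\partial_2y|h^{-1}\partial_ty)$ and
\[
E_h(y)=\frac1{h^2}\int_\Omega Y\,W(\nabla_hy\,A_h)\dd x\dd t.
\]
There are no loads or boundary conditions and, as in \cite{S1,S2}, self-contact is disregarded. Multiplying $W$ by a constant, \emph{we assume from now on that $\mu=12(1-\nu)$}. The constant in \eqref{edge} is then
\[
\gamma=(\sigma-\nu)^2/k_0,\qquad k_0:=(3(1-\nu^2))^{1/4}.
\]

\subsection{The Kirchhoff energy and its minimizers}
For $s\in[-1,1]$ and $M\in\mathbb M^{2\times2}_{sym}$ let
\[
q_s(M)=(1-s)|M|^2+s(\tr M)^2=(\tr M)^2-2(1-s)\det M,
\]
and let $q_s(\cdot,\cdot)$ be the associated bilinear form. Given $T\in\mathbb M^{2\times2}_{sym}$, we denote by $\widehat T$ the block diagonal $3\times3$ matrix with blocks $T$ and $-\frac\nu{1-\nu}\tr T$. A direct computation gives, for symmetric $A$,
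\begin{equation}\label{planestress}
D^2W(I)[\widehat T,A]=24\,q_\nu(T,\check A).
\end{equation}
In particular $\frac12Q_3(\widehat T)=12q_\nu(T)$ and $\frac12Q_3(A)\ge12q_\nu(\check A)$. We define
\begin{equation}\label{defK}
\bar B=\int_JY\check B\dd t,\qquad \bar M=12\int_JtY\check B\dd t,\qquad K=(1-\nu)\bar M+\nu(\tr\bar M)I,
\end{equation}
and assume that $K\ne0$. Let $\kappa>0$ be the largest modulus of an eigenvalue of $K$, and set
\begin{gather*}
\sigma=\frac{\det K}{\kappa^2},\qquad W_0=12\int_JYq_\nu(\check B-\bar B)\dd t-\kappa^2,\\
\cM=\bigl\{(Ka\cdot a)\,a\otimes a:\ |a|=1,\ |Ka\cdot a|=\kappa\bigr\}.
\end{gather*}
The set $\cM$ is a point if $|\sigma|<1$, two points if $\sigma=-1$, and a circle if $\sigma=1$.

If $M_*=\pm\kappa\,a\otimes a\in\cM$, then $K=\pm\kappa(a\otimes a+\sigma a^\perp\otimes a^\perp)$. Hence $q_\nu(M,\bar M)=K:M=q_\sigma(M,M_*)$ for all symmetric $M$. Expanding the square and using \eqref{moments}, we obtain for all symmetric $m,M$ the identity
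\begin{multline}\label{key}
12\int_JYq_\nu(m-tM+\check B-\bar B)\dd t\\=W_0+12q_\nu(m)+q_\sigma(M-M_*)-2(\sigma-\nu)\det M.
\end{multline}

To treat both signs of $\sigma$ at once, we introduce the linear maps
\[
(p(M),w(M))=\begin{cases}(\tr M,\ M_{11}-M_{22}-2iM_{12})&\text{if }\sigma\ge0,\\ (M_{11}-M_{22}+2iM_{12},\ \tr M)&\text{if }\sigma<0.\end{cases}
\]
In both cases $|p|^2+|w|^2=2|M|^2$, $|p|^2-|w|^2=\pm4\det M$, and
\begin{equation}\label{CR}
\bar\partial\,w(D^2u)=\partial\,p(D^2u)\quad\text{for every }u.
\end{equation}
Moreover $q_\sigma=\frac{1+|\sigma|}2|p|^2+\frac{1-|\sigma|}2|w|^2$, and $q_\nu=(1-b_0)|p|^2+b_0|w|^2$ with $b_0=\frac{1\mp\nu}2\in[\frac14,\frac34]$. It follows that
\begin{equation}\label{mix}
q_\sigma-2(\sigma-\nu)g\det=(1-g)q_\sigma+gq_\nu\ge b_0\Bigl(\frac13|p|^2+g|w|^2\Bigr)\quad\text{for }|g|\le1,
\end{equation}
because the coefficient of $|p|^2$ in the middle expression is at least $\frac12-\frac14|g|\ge\frac14$.

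Let $u\in W^{2,2}(\omega,\R^3)$ be an isometric immersion, with normal $n=\partial_1u\times\partial_2u$ and second fundamental form $\mathrm{II}_u=n\cdot D^2u$. We recall from \cite{FJM1} that $D^2u=n\otimes\mathrm{II}_u$, that $\det\mathrm{II}_u=0$, and that $\mathrm{II}_u$ is curl free, hence locally a Hessian. By \eqref{key} the Kirchhoff energy of \cite{S1,S2} can be written, for any $M_*\in\cM$, as
\[
E_0(u)=W_0|\omega|+\int_\omega q_\sigma(\mathrm{II}_u-M_*)\dd x.
\]
For $M=k\,a\otimes a$ we denote by $\cC_M$ the set of isometric immersions with $\mathrm{II}_u\equiv M$. It consists of the rigid motions of the cylinder
\[
u_M(x)=\frac{\sin(k\,a\cdot x)}k\,a+(a^\perp\cdot x)\,a^\perp+\frac{1-\cos(k\,a\cdot x)}k\,e_3 .
\]
The following fact is due to Schmidt; we include a short proof.

\begin{lemma}\label{cyl}
One has $E_0(u)=W_0|\omega|$ if and only if $u\in\cC_M$ for some $M\in\cM$.
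\end{lemma}

\begin{proof}
If $E_0(u)=W_0|\omega|$, then $p(\mathrm{II}_u)$ is constant, so $w(\mathrm{II}_u)$ is holomorphic by \eqref{CR}. Since $\det\mathrm{II}_u=0$, it has constant modulus and is therefore constant. Hence $\mathrm{II}_u\equiv k\,a\otimes a$ with $|a|=1$. Finally,
\[
q_\sigma(k\,a\otimes a-M_*)=(k-Ka\cdot a)^2+\kappa^2-(Ka\cdot a)^2
\]
vanishes exactly when $k\,a\otimes a\in\cM$.
\end{proof}

\section{Selection of global minimizers}

In this section we compute the $\Gamma$-limit of $(E_h-W_0|\omega|)/\ell$. Throughout, $h$ tends to zero along an arbitrary sequence, and subsequences are not relabeled.

\subsection{Strong convergence of the strains}
We begin with the results of Friesecke, James and M\"uller that we need. Part (i) is \cite[Theorem 6]{FJM1}. Part (ii) is contained in Theorem 4.1 and in the proof of Theorem 6.1 (i) of \cite{FJM}.

\begin{proposition}\label{rigidity}
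Let $V\subset\R^2$ be a bounded connected Lipschitz open set, let $y_h\in W^{1,2}(V\times J,\R^3)$, and set $\delta_h=\|\dist(\nabla_hy_h,SO(3))\|_{L^2}$.
\begin{itemize}
\item[(i)] For small $h$ there exist $R_h:V\to SO(3)$, $\tilde R_h\in W^{1,2}(V,\mathbb M^{3\times3})$ and $\bar R_h\in SO(3)$ such that $|\tilde R_h|\le C$ and
\begin{gather*}
\|\nabla_hy_h-R_h\|_{L^2}+\|R_h-\tilde R_h\|_{L^2}\le C\delta_h,\\
\|\nabla\tilde R_h\|_{L^2}+\|R_h-\bar R_h\|_{L^2}\le C\delta_h/h,
\end{gather*}
where $C$ depends only on $V$ and $J$.
\item[(ii)] Assume that $\delta_h\le Ch$ and that the means of $y_h$ are bounded. Then, along a subsequence, $y_h\to u$ in $W^{1,2}$ and $\nabla_hy_h\to(\nabla u|n)$ in $L^2$, where $u\in W^{2,2}(V,\R^3)$ is an isometric immersion with normal $n$. Moreover $G_h:=(R_h^T\nabla_hy_h-I)/h$ converges weakly in $L^2$ to some $G$, and $\check G+t\,\mathrm{II}_u$ does not depend on $t$.
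\end{itemize}
\end{proposition}

Given deformations $y_h$ of $\Omega$, we set
\[
S_h=\frac1hS(\nabla_hy_h),\qquad d_h=\frac1h\dist(\nabla_hy_hA_h,SO(3)),
\]
and note that $|S_h|\le h^{-1}\dist(\nabla_hy_h,SO(3))\le C(1+d_h)$. The next statement is the counterpart of \cite[Proposition 4.1]{CRS} at the three-dimensional level.

\begin{proposition}\label{compact}
Let $y_h$ have bounded means and satisfy $\limsup_hE_h(y_h)\le W_0|\omega|$. Then there are a subsequence, $M_*\in\cM$, and $u_*\in\cC_{M_*}$ with normal $n_*$, such that $y_h\to u_*$ in $W^{1,2}(\Omega)$ and $\nabla_hy_h\to(\nabla u_*|n_*)$ in $L^2(\Omega)$. Furthermore $d_h^2$ is equi-integrable, and $S_h$ converges strongly in $L^2(\Omega)$ to a limit $S_*$ with $12\int_JtY\check S_*\dd t=-M_*$.
\end{proposition}

\begin{proof}
By assumption (ii) on $W$ we can apply Proposition \ref{rigidity}. We call $u_*$ the limit of $y_h$. Let $\chi_h$ be the characteristic function of $\{|G_h|\le h^{-1/4}\}$. Then $\chi_h\to1$ in measure, so $\chi_h(G_h+B)\rightharpoonup G+B$ in $L^2$. Taylor's formula gives
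\[
E_h(y_h)\ge\frac12\int_\Omega YQ_3(\chi_h(G_h+B))+c\int_\Omega(1-\chi_h)d_h^2-Ch^{1/4}.
\]
On the other hand, \eqref{planestress} and \eqref{key} yield
\[
\frac12\int_\Omega YQ_3(G+B)\ge E_0(u_*)\ge W_0|\omega|.
\]
By weak lower semicontinuity and the energy bound, both of the last inequalities are equalities. So $u_*\in\cC_{M_*}$ for some $M_*\in\cM$, by Lemma \ref{cyl}. For the same reason $\int(1-\chi_h)d_h^2\to0$ and $\int YQ_3(\chi_h(G_h+B))\to\int YQ_3(G+B)$. As $Q_3$ is positive definite on symmetric matrices, $\chi_h\sym G_h\to\sym G$ strongly.

Where $\chi_h=1$ we have $|S_h-\sym G_h|\le C\sqrt h$ by \eqref{biot}, and $d_h\le C(1+|S_h|)$. Elsewhere $d_h$ and $S_h$ tend to zero in $L^2$. The remaining claims follow with $S_*=\sym G$.
\end{proof}

\subsection{Reduction to a two-dimensional energy}\label{reduction}
In this subsection we fix a sequence which converges as in Proposition \ref{compact} and satisfies
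\begin{equation}\label{bound}
E_h(y_h)\le W_0|\omega|+C\ell.
\end{equation}
Functions on $\Omega$ are extended by zero to $\R^2\times J$. By Proposition \ref{compact} there are numbers $\eta=\eta_h\to0$ with $\eta\ge h^{1/6}$ such that
\begin{equation}\label{eta}
\sup_x\int_{B_\ell(x)\times J}d_h^2\le\eta^2,\qquad\sup_{|z|\le\ell}\|S_h(\cdot+z,\cdot)-S_h\|_{L^2(\R^2\times J)}\le\eta^2.
\end{equation}
We average over the length $\e:=\eta\ell\ge h^{2/3}$. Let $\varphi_\e\ge0$ be a standard mollifier on $\R^2$ supported in $B_\e$, and write $\av v=\int_JY(t)\,\varphi_\e*v(\cdot,t)\dd t$. Dropping the index $h$, we define
\begin{equation}\label{averages}
\begin{gathered}
u=\av{y_h},\qquad m=\av{\check S_h}+\bar B,\qquad\bar d=\av{d_h^2}^{1/2},\\
\rho(x)^2=1+\frac1{\e^2}\int_{B_\e(x)\times J}d_h^2,\qquad \zeta=\e\rho^2+h\int_J|\nabla\varphi_\e*S_h|\dd t.
\end{gathered}
\end{equation}
By \eqref{eta} and Fubini's theorem,
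\begin{equation}\label{rho}
\e(\rho+\bar d)\le C\eta,\qquad\|\rho\|_{L^2(\omega)}\le C,\qquad\rho(x)^2\le1+\frac C{\e^2}\int_{B_{2\e}(x)}\bar d^2.
\end{equation}
Since $\nabla\varphi_\e$ has mean zero, \eqref{eta} also gives $h\|\nabla\varphi_\e*S_h\|_{L^2}\le Ch\eta^2/\e=C\e$. Hence, setting $X:=\e\int_{\omega_\e}\rho^3\dd x\ge c\e$, we have
\begin{equation}\label{zeta}
\zeta\le C\rho,\qquad\|\zeta\|_{L^2(\omega_\e)}\to0,\qquad\int_{\omega_\e}\rho\zeta\dd x\le CX.
\end{equation}

Next we extend the fields $\tilde R_h$ of Proposition \ref{rigidity} and their limit $(\nabla u_*|n_*)$ to $\R^2$, by a fixed linear extension operator whose range consists of functions supported in a fixed ball. Then $\tilde R_h\to(\nabla u_*|n_*)$ weakly in $W^{1,2}(\R^2)$ and strongly in $L^2(\R^2)$, and
\begin{equation}\label{frame}
\|\av{\nabla_hy_h}-\tilde R_h\|_{L^2(\omega_\e)}\le Ch+\|\varphi_\e*\tilde R_h-\tilde R_h\|_{L^2}\le C\e.
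\end{equation}
We put
\[
n_h=\tilde R_he_3,\qquad Z=D^2u-n_h\otimes M_*.
\]

\begin{proposition}\label{twodim}
The following holds for small $h$.
\begin{itemize}
\item[(i)] $\|D^2u-D^2u_*\|_{L^2(\omega_\e)}\to0$ and $\int_{\omega_\e}\Lambda(|\nabla u-\nabla u_*|^2+|n_h-n_*|^2)=o(\ell)$.
\item[(ii)] Let $f=(\bar d-C_1(1+|m|+|D^2u|))_+$ with a suitable constant $C_1$. For every $g\in C^\infty(\omega)$ with $g=1$ on $\{r\le2\e\}$,
\begin{equation}\label{master}
\begin{split}
E_h(y_h)-W_0|\omega|\ge{}&\int_{\omega_\e}\bigl[12q_\nu(m)-2(\sigma-\nu)h\cof D^2g:m\bigr]\\
&+\int_{\omega_\e}\bigl[q_\sigma(Z)-2(\sigma-\nu)g\det D^2u\bigr]\\
&+c\int_{\omega_\e}f^2+c\int_{\R^2\setminus\omega_\e}\bar d^2-CX-C\e^2\int_{\omega_\e}|D^2g|\rho^2.
\end{split}
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
For $x\in\omega_\e$ let $n$ and $M$ be the unit vector and the matrix given by Lemma \ref{kinematics}.

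(i) By \eqref{k1}, \eqref{k2} and \eqref{moments} we have $D^2u=-12\av{\nabla_hy_he_3}\otimes\av{t\check S_h}+O(\zeta)$ on $\omega_\e$. The first factor is uniformly bounded there, by \eqref{k1} and \eqref{rho}, and converges to $n_*$ in $L^2$. Moreover $-12\av{t\check S_h}\to M_*$ in $L^2$ by Proposition \ref{compact}. With \eqref{zeta} this proves the first claim. The second follows from \eqref{frame}, from $\e^2=o(\ell)$, and from \eqref{strip} applied to $\tilde R_h-(\nabla u_*|n_*)$.

(ii) We first observe that
\begin{equation}\label{elastic}
h^{-1}S(\nabla_hy_hA_h)=S_h+B+O(h(1+d_h^2)).
\end{equation}
Indeed, where $hd_h$ is smaller than a suitable constant, $\nabla_hy_h$ is a rotation times $I+hS_h$, and we apply \eqref{biot} to $(I+hS_h)A_h$. Elsewhere every term is bounded by $C(1+d_h)\le Chd_h^2$.

Fix $x\in\omega_\e$ and let $T(t)=m(x)-tM+\check B(t)-\bar B$. For a suitable $C_1$ we have
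\[
|\widehat T(t)|\le C_1(1+|m(x)|+|D^2u(x)|)\le C\rho(x),
\]
and $h\rho\to0$ uniformly. We apply Lemma \ref{convex} to $\nabla_hy_h(x',t)A_h(t)$ and $h\widehat T(t)$, and average with the weight $Y(t)\varphi_\e(x-x')$. By \eqref{planestress}, \eqref{elastic} and \eqref{k2}, the linear term, divided by $h^2$, has average $24\int_JYq_\nu(T)+O(\rho\zeta)$. By the triangle inequality the average of $(d_h-|\widehat T|)_+^2$ is at least $f(x)^2$. Since $h\rho^3\le\rho\zeta$, we find
\[
h^{-2}\av{W(\nabla_hy_hA_h)}(x)\ge12\int_JYq_\nu(T)\dd t+cf^2-C\rho\zeta.
\]
We evaluate the integral by \eqref{key}. By \eqref{k1}, up to errors $O(\rho\zeta)$ we can replace $\det M$ by $\det D^2u$, and $q_\sigma(M-M_*)$ by $q_\sigma(D^2u-\av{\nabla_hy_he_3}\otimes M_*)$. For $x\notin\omega_\e$ we only use $h^{-2}\av{W(\nabla_hy_hA_h)}\ge c\bar d^2$.

Now we integrate over $x\in\R^2$. The left-hand side gives $E_h(y_h)$. Using \eqref{zeta}, \eqref{frame} and $|\omega\setminus\omega_\e|\le C\e$, we obtain \eqref{master} for $g\equiv1$.

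For general $g$, the function $1-g$ has compact support in $\omega_\e$. Two integrations by parts give
\[
\int(1-g)\det D^2u=\frac12\int\cof D^2g:\nabla u^T\nabla u,\qquad\int\cof D^2g=0.
\]
By \eqref{k3} the first quantity equals $h\int\cof D^2g:m+O(\e^2\int|D^2g|\rho^2)$. This proves \eqref{master}.
\end{proof}

The bounds \eqref{rho} only give $X=O(\eta)$. To show that $X=o(\ell)$ we test \eqref{master} with
\[
g_0=\varphi_\ell*\min\{1,e^{2-r/\ell}\}.
\]
Since $r$ is $1$-Lipschitz, this function satisfies
\begin{equation}\label{g0}
g_0=1\text{ on }\{r\le\ell\},\qquad\Lambda\le g_0\le1,\qquad g_0+\ell|\nabla g_0|+\ell^2|D^2g_0|\le C\Lambda.
\end{equation}

\begin{proposition}\label{apriori}
Under the assumption \eqref{bound} one has $\int_{\omega_\e}\Lambda(\rho^2+|D^2u|^2)\le C\ell$ and $X=o(\ell)$.
\end{proposition}

\begin{proof}
Let $p=p(Z)$ on $\omega_\e$ and $p=0$ elsewhere. Consider the finite quantity
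\[
D=\ell+\int_{\omega_\e}\bigl(|m|^2+|p|^2+f^2+\Lambda|Z|^2\bigr)+\int_{\R^2\setminus\omega_\e}\bar d^2.
\]
Recall that $n_h$ is bounded on $\omega$ and that $\int_\omega\Lambda\le C\ell$. The values of $\Lambda$ on a ball of radius $2\e$ are comparable, so the definition of $f$ and \eqref{rho} give
\begin{equation}\label{weighted}
\int_{\R^2}\Lambda\bar d^2+\int_{\omega_\e}\Lambda(\rho^2+|D^2u|^2)\le CD.
\end{equation}
Take $g=g_0$ in \eqref{master}. The first integrand is at least $c|m|^2-C\Lambda$. Since $|\det D^2u-\det Z|\le C(1+|Z|)$, by \eqref{mix} and Young's inequality the second one is at least $c|p|^2+c\Lambda|Z|^2-C\Lambda$. Together with \eqref{bound} and \eqref{weighted} this yields
\[
cD\le C\ell+CX+C\eta^2D.
\]
It therefore suffices to prove that $X\le C\eta D$, for then $D\le C\ell$ for small $h$.

By \eqref{CR}, the function
\[
w^0=w(D^2u)-\cB p-p(M_*)\,\cB n_h
\]
is holomorphic in $\omega_\e$. It is bounded in $L^2(\omega_\e)$ by Proposition \ref{twodim} (i). As $\cB n_h$ is bounded in $W^{1,2}$, \eqref{strip} gives $\int_{\omega_\e}\Lambda|w^0|^2\le CD$. We claim that
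\begin{equation}\label{L4}
\|w^0\|^2_{L^4(\omega_{3\ell})}\le CD/\ell.
\end{equation}
Let $\chi$ be a cut-off function with $\chi=0$ on $\{r\le\ell\}$, $\chi=1$ on $\omega_{3\ell}$ and $|\nabla\chi|\le C/\ell$. Given $\psi\in L^{4/3}(\omega)$, its Cauchy transform $v$ satisfies $\bar\partial v=\psi$ and, by the Calder\'on--Zygmund inequality, $\|v\|_{W^{1,4/3}(\omega)}\le C\|\psi\|_{L^{4/3}}$. Using \eqref{strip} once more,
\[
\Bigl|\int\chi w^0\psi\Bigr|=\Bigl|\int w^0v\,\bar\partial\chi\Bigr|\le\frac C\ell\int_{\omega_\e}\Lambda|w^0||v|\le C(D/\ell)^{1/2}\|\psi\|_{L^{4/3}},
\]
which proves \eqref{L4}.

By \eqref{rho} and Jensen's inequality, $X\le C\e+C\e\int_{\R^2}\bar d^3$. On $\{r\le3\ell\}$ we have $\e\bar d^3\le C\eta\Lambda\bar d^2$, so this set contributes at most $C\eta D$. On $\omega_{3\ell}$ we have $\bar d\le f_1+f_2$ with
\[
f_1=f+C(|m|+|p|+|\cB p|),\qquad f_2=C(1+|\cB n_h|+|w^0|).
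\]
Distinguishing the cases $f_1\ge f_2$ and $f_1<f_2$, we get $\e\bar d^3\le C\eta f_1^2+8\e f_2^3$. Now $\int f_1^2\le CD$. Moreover $\int_{\omega_{3\ell}}f_2^3\le CD/\ell$, by \eqref{L4} and the inequality $\int|w^0|^3\le\|w^0\|_{L^2}\|w^0\|_{L^4}^2$. Since $\e=\eta\ell$, we conclude that $X\le C\eta D$.
\end{proof}

\subsection{Stability of the boundary layer}
We call $\theta\in C_c^\infty(\R^2,[0,1])$ an \emph{admissible cut-off} if it is supported in a tubular neighborhood $O$ of the smooth part of $\partial\omega$ in which the signed distance is smooth. On $O\cap\overline\omega$ we set $N=\nabla r$ and $\tau=N^\perp$. If $\Gamma$ is continuous with compact support in $(O\cap\overline\omega)\times[0,\infty)$, tubular coordinates give
\begin{equation}\label{layer}
\lim_{\ell\to0}\frac1\ell\int_\omega\Gamma\Bigl(x,\frac{r(x)}\ell\Bigr)\dd x=\int_{\partial\omega}\int_0^\infty\Gamma(x,s)\dd s\dd\cH^1(x).
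\end{equation}

The classical profile of the layer is $\Psi_*(s)=e^{-s}(\cos s+\sin s)$. It is the second derivative of $\Phi_*(s)=\frac12e^{-s}(\cos s-\sin s)$, and
\begin{equation}\label{integrals}
\int_0^\infty\Psi_*=1,\qquad\int_0^\infty\Psi_*^2=\frac34,\qquad\int_0^\infty(\Psi_*'')^2=1,\qquad\int_0^\infty\Phi_*^2=\frac1{16}.
\end{equation}
We call $\Psi\in C_c^\infty([0,\infty))$ an \emph{admissible profile} if $\Psi=1$ near $0$ and
\begin{equation}\label{profile}
-\frac1{20}\le\Psi\le1,\qquad\Psi>0\text{ on }[0,2],\qquad\int_0^2\Psi>1,\qquad\int_0^\infty\Psi_-\le\frac1{10},
\end{equation}
where $\Psi_\pm=\max\{\pm\Psi,0\}$. The function $\Psi_*$ takes values in $[-e^{-\pi},1]$, where $e^{-\pi}<\frac1{20}$, and it is positive on $[0,\frac{3\pi}4)$. From $\int_s^\infty\Psi_*=e^{-s}\cos s$ we get
\[
\int_0^2\Psi_*=1-e^{-2}\cos2>1,\qquad\int_0^\infty(\Psi_*)_-=\frac{e^{-3\pi/4}}{\sqrt2\,(1-e^{-\pi})}<0.08.
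\]
Also $\Psi_*(0)=1$ and $\Psi_*'(0)=0$. Extending $\Psi_*$ by $1$ to the left, translating, mollifying and cutting off at infinity, we see that $\Psi_*$ is a limit of admissible profiles in $W^{2,2}(0,\infty)$.

The next lemma shows that the negative part of the profile does no harm in \eqref{mix}.

\begin{lemma}\label{stable}
Let $\theta$ and $\Psi$ be admissible, let $k>0$ be smooth on $O\cap\overline\omega$, and set $g_1=\theta\,\Psi(kr/\ell)$. Let $\e=o(\ell)$, and let $p_h\in L^2(\R^2,\mathbb C^3)$ vanish outside $\omega_\e$. Assume that $w_h=\cB p_h+w_h^0+w_h^1$ in $\omega_\e$, where $w_h^0$ is holomorphic and
\[
\|w_h^0\|_{L^2(\omega_\e)}\to0,\qquad\int_{\omega_\e}\Lambda|w_h^1|^2=o(\ell).
\]
Then
\[
\int_{\omega_\e}\Bigl(\frac13|p_h|^2+g_1|w_h|^2\Bigr)\dd x\ge-o(\ell).
\]
\end{lemma}

\begin{proof}
Write $\|v\|_\pm^2=\int_{\omega_\e}(g_1)_\pm|v|^2$. Choose $s_0>0$ with $\int_{s_0}^2\Psi\ge1$, and define $P$ by
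\[
P''=\tfrac1{10}\Psi\,\mathbf 1_{(s_0,2)}-\Psi_-,\qquad P(0)=P'(0)=0.
\]
By \eqref{profile} we have $P'\ge0$, hence $P\ge0$. Moreover $P$ vanishes on $[0,s_0]$ and is affine for large $s$. Since $\e=o(\ell)$, for small $h$ the nonnegative $C^{1,1}$ function $\psi=\ell^2\theta k^{-2}P(kr/\ell)$ has compact support in $\omega_\e$. It satisfies $\Delta\psi=\theta P''(kr/\ell)+O(\ell)$ uniformly. As $|w_h^0|^2$ is subharmonic,
\[
0\le\int|w_h^0|^2\Delta\psi\le\frac1{10}\|w_h^0\|_+^2-\|w_h^0\|_-^2+o(\ell).
\]
We have $(g_1)_+\le1$, $(g_1)_-\le\frac1{20}$ and $|g_1|\le C\Lambda$. Since $\cB$ is an isometry, it follows that
\begin{align*}
\|w_h\|_-&\le20^{-1/2}\|p_h\|_{L^2}+10^{-1/2}\|w_h^0\|_++o(\sqrt\ell)\\
&\le(20^{-1/2}+10^{-1/2})\|p_h\|_{L^2}+10^{-1/2}\|w_h\|_++o(\sqrt\ell).
\end{align*}
Now $3(20^{-1/2}+10^{-1/2})^2+\frac1{10}=\frac{11+6\sqrt2}{20}<1$. The inequalities of Cauchy--Schwarz and Young therefore give $\|w_h\|_-^2\le\frac13\|p_h\|_{L^2}^2+\|w_h\|_+^2+o(\ell)$, which is the claim.
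\end{proof}

\subsection{$\Gamma$-convergence to the edge energy}
With $\cF$ as in \eqref{edge}, we define on $L^2(\Omega,\R^3)$
\[
E_1(u)=\begin{cases}\cF(M)&\text{if $u\in\cC_M$ for some $M\in\cM$,}\\+\infty&\text{otherwise.}\end{cases}
\]
The main result of the paper reads as follows.

\begin{theorem}\label{main}
The functionals $(E_h-W_0|\omega|)/\sqrt h$ $\Gamma$-converge to $E_1$. More precisely:
\begin{itemize}
\item[(i)] if $y_h\to u_*$ in $L^2(\Omega,\R^3)$, then
\[
\liminf_{h\to0}\frac{E_h(y_h)-W_0|\omega|}{\sqrt h}\ge E_1(u_*);
\]
\item[(ii)] for every $M_*\in\cM$ and $u_*\in\cC_{M_*}$ there are $y_h\to u_*$ in $W^{1,2}(\Omega,\R^3)$ such that
\[
\lim_{h\to0}\frac{E_h(y_h)-W_0|\omega|}{\sqrt h}=\cF(M_*).
\]
\end{itemize}
\end{theorem}

\begin{proof}
In both parts we write $k_\tau=M_*\tau\cdot\tau=\cof M_*\,N\cdot N$ and $\alpha=(\sigma-\nu)k_\tau$.

\medskip
{\bf Lower bound (i)}: We may assume that the lower limit is a limit and is not $+\infty$. By Proposition \ref{compact} we are then in the situation of Subsection \ref{reduction}, whose notation we keep. Integrals without a domain are taken over $\omega_\e$.

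Fix $\delta\in(0,1)$, an admissible profile $\Psi$ and an admissible cut-off $\theta$. Set
\[
k=k_0(k_\tau^2+\delta)^{1/4},\qquad g_1=\theta\,\Psi(kr/\ell),\qquad g=g_1+(1-\theta)g_0.
\]
Then $|g|\le1$, $|g|+\ell^2|D^2g|\le C\Lambda$, and $g=1$ on $\{r\le2\e\}$ for small $h$. Let $I_1$ and $I_2$ be the first two integrals in \eqref{master}. Proposition \ref{apriori} gives
\begin{equation}\label{I12}
E_h(y_h)-W_0|\omega|\ge I_1+I_2-o(\ell).
\end{equation}
Below, $C'$ denotes constants which do not depend on $\theta$. With $L_\theta=\int_{\partial\omega}(1-\theta)\dd\cH^1$, local graph coordinates and the continuity of $\theta$ give
\begin{equation}\label{corner}
\int_\omega(1-\theta)\Lambda\le C'L_\theta\,\ell+o(\ell).
\end{equation}

\emph{The stretching term.} For symmetric $T$ the minimum of $12q_\nu(m)-2T:m$ over $m$ is $-q_{-\nu}(T)/(12(1-\nu^2))=-q_{-\nu}(T)/(4k_0^4)$. By \eqref{g0},
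\[
\bigl|h\cof D^2g-\theta k^2\Psi''(kr/\ell)\,\tau\otimes\tau\bigr|\le C'(1-\theta)\Lambda+C\ell\Lambda.
\]
Since $q_{-\nu}(\tau\otimes\tau)=1$, we deduce from \eqref{layer} and \eqref{corner} that
\begin{equation}\label{I1}
\liminf_h\frac{I_1}\ell\ge-\frac{(\sigma-\nu)^2}{4k_0^4}\int_{\partial\omega}k^3\dd\cH^1\int_0^\infty(\Psi'')^2-C'L_\theta.
\end{equation}

\emph{The bending term.} We subtract from $u$ the expected boundary layer. Let $\Phi\in C_c^\infty([0,\infty))$ satisfy $\Phi''=\Psi$, and put
\[
v=\ell^2\theta\alpha k^{-2}\Phi(kr/\ell)\,n_*,\qquad\xi=\alpha g_1,\qquad z=u-u_*-v,\qquad\tilde Z=Z-D^2v.
\]
Then $|\nabla v|\le C\ell$ and
\begin{equation}\label{Dv}
D^2v=\xi\,n_*\otimes(N\otimes N)+O(\ell\Lambda),\qquad\tilde Z=D^2z-(n_h-n_*)\otimes M_*.
\end{equation}
By Propositions \ref{twodim} and \ref{apriori}, for small $h$,
\begin{equation}\label{z}
\begin{gathered}
\int\Lambda|D^2z|^2\le C'\ell,\qquad\int|D^2z|^2+|\tilde Z|^2\to0,\\
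\int\Lambda\bigl(|\nabla z|^2+|\tilde Z-D^2z|^2\bigr)=o(\ell).
\end{gathered}
\end{equation}

Tangential derivatives of $\nabla z$ do not contribute to linear terms. Indeed, let $\Gamma$ be as in \eqref{layer} and smooth. Since $\tau\cdot\nabla r=0$, the field $\Gamma(x,r/\ell)\tau$ is tangent to $\partial\omega_\e$ and its divergence is bounded by $C\Lambda$. An integration by parts and \eqref{z} give
\begin{equation}\label{tangential}
\Bigl|\int\Gamma(x,r/\ell)\,(\tau\cdot\nabla)\nabla z\Bigr|\le C\int\Lambda|\nabla z|=o(\ell).
\end{equation}
Let $z_{NN}=(n_*\cdot D^2z)N\cdot N$. For symmetric $A$ we have $q_\sigma(A,N\otimes N)=AN\cdot N+\sigma A\tau\cdot\tau$. Hence \eqref{Dv}--\eqref{tangential} imply
\begin{equation}\label{exp1}
\int q_\sigma(Z)=\int q_\sigma(\tilde Z)+2\int\xi z_{NN}+\int\xi^2+o(\ell).
\end{equation}
Next, $D^2u=D^2z+n_*\otimes(M_*+\xi N\otimes N)+O(\ell\Lambda)$, so that
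\[
\det D^2u=\det D^2z+(\cof M_*+\xi\,\tau\otimes\tau):(n_*\cdot D^2z)+k_\tau\xi+O\bigl(\ell\Lambda(1+|D^2z|)\bigr).
\]
We multiply by $(\sigma-\nu)g_1$ and integrate. By \eqref{tangential} only the $NN$-entry, which is $k_\tau$, of the matrix $\cof M_*+\xi\,\tau\otimes\tau$ contributes. Since $(\sigma-\nu)k_\tau g_1=\xi$, we get
\begin{equation}\label{exp2}
(\sigma-\nu)\int g_1\det D^2u=(\sigma-\nu)\int g_1\det D^2z+\int\xi z_{NN}+\int\xi^2+o(\ell).
\end{equation}
For the rest of $g$ we use the same expansion with \eqref{corner}, \eqref{z} and the Cauchy--Schwarz inequality:
\begin{equation}\label{exp3}
\int(1-\theta)g_0\,|\det D^2u-\det D^2z|\le C'L_\theta^{1/2}\ell+o(\ell).
\end{equation}
Finally $\int\Lambda|\det D^2z-\det\tilde Z|=o(\ell)$ by \eqref{z}. When we combine \eqref{exp1}--\eqref{exp3}, the terms containing $z_{NN}$ cancel and we are left with
\begin{equation}\label{I2}
I_2\ge\int\bigl[q_\sigma(\tilde Z)-2(\sigma-\nu)g\det\tilde Z\bigr]-\int\xi^2-C'L_\theta^{1/2}\ell-o(\ell).
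\end{equation}

Let $p_h=p(\tilde Z)$, extended by zero outside $\omega_\e$, and $w_h=w(\tilde Z)$. By \eqref{mix} and $g\ge g_1$, the first integral in \eqref{I2} is at least $b_0\int(\frac13|p_h|^2+g_1|w_h|^2)$. We have $w_h=\cB p_h+w_h^0+w_h^1$ with
\begin{align*}
w_h^0&=w(D^2z)-\cB p_h-p(M_*)\,\cB(n_h-n_*),\\
w_h^1&=p(M_*)\,\cB(n_h-n_*)-w(M_*)(n_h-n_*).
\end{align*}
By \eqref{CR} and \eqref{Dv} the function $w_h^0$ is holomorphic in $\omega_\e$, and by \eqref{z} it tends to zero in $L^2(\omega_\e)$. The function $w_h^1$ is bounded in $W^{1,2}$ and tends to zero in $L^2$, so $\int\Lambda|w_h^1|^2=o(\ell)$ by \eqref{strip}. Lemma \ref{stable} thus shows that the first integral in \eqref{I2} is at least $-o(\ell)$.

\emph{Conclusion.} We compute $\int\xi^2$ by \eqref{layer}, insert \eqref{I1} and \eqref{I2} into \eqref{I12}, and then let $L_\theta\to0$. This gives
\begin{multline*}
\liminf_h\frac{E_h(y_h)-W_0|\omega|}\ell\\\ge-(\sigma-\nu)^2\int_{\partial\omega}\Bigl(\frac{k^3}{4k_0^4}\int_0^\infty(\Psi'')^2+\frac{k_\tau^2}k\int_0^\infty\Psi^2\Bigr)\dd\cH^1.
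\end{multline*}
Let $\Psi\to\Psi_*$ in $W^{2,2}$ and $\delta\to0$. By \eqref{integrals} the integrand converges boundedly to $(\frac14+\frac34)|k_\tau|^{3/2}/k_0$. So the right-hand side tends to $\cF(M_*)$.

\medskip
{\bf Upper bound (ii)}: Let $\theta$ be an admissible cut-off on whose support $k_\tau\neq0$, let $\Phi\in C_c^\infty([0,\infty))$, and set
\begin{gather*}
k=k_0|k_\tau|^{1/2},\qquad b(x,s)=\theta\alpha k^{-2}\Phi(ks),\\
m=-k_\tau b\,(\tau\otimes\tau-\nu N\otimes N),\qquad M=M_*+\partial_s^2b\,N\otimes N.
\end{gather*}
The matrix $m+bM_*-\frac12(\partial_sb)^2N\otimes N$ has vanishing $\tau\tau$-entry. Integrating from $s=+\infty$, we therefore find a smooth compactly supported $\beta(x,s)\in\R^2$ such that
\begin{equation}\label{beta}
\sym(\partial_s\beta\otimes N)=m+bM_*-\tfrac12(\partial_sb)^2N\otimes N.
\end{equation}
From now on these functions are evaluated at $s=r(x)/\ell$. We define
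\[
u_h=u_*+hb\,n_*+\nabla u_*\,(h\ell\beta-h\bar Bx),
\]
and we call $\mathbf n_h$ the unit normal of $u_h$. Put $\epsilon_h=h+\ell\Lambda$, so that $\int_\omega\epsilon_h\le Ch$. Since $\nabla n_*=-\nabla u_*M_*$,
\[
\nabla u_h=\nabla u_*\bigl(I+h(\partial_s\beta\otimes N-bM_*-\bar B)\bigr)+n_*\otimes\bigl(\ell\,\partial_sb\,N+O(h)\bigr)+O(h\epsilon_h).
\]
Moreover $D^2u_h=n_*\otimes M+O(\epsilon_h)$. With \eqref{beta} we infer that $\mathbf n_h=n_*+O(\epsilon_h)$ and
\[
\nabla u_h^T\nabla u_h=I+2h(m-\bar B)+O(h\epsilon_h),\qquad\nabla u_h^T\nabla\mathbf n_h=-M+O(\epsilon_h).
\]
Let $T=m-tM+\check B-\bar B$, and let $j(x,t)\in\R^3$ be the unique vector with
\[
\begin{pmatrix}m-tM-\bar B&0\\0&0\end{pmatrix}+\sym(j\otimes e_3)+B=\widehat T.
\]
Then $|j|\le C$ and $|\nabla j|\le C\Lambda/\ell$. We set
\[
y_h(x,t)=u_h+ht\,\mathbf n_h+h^2(\nabla u_*|n_*)\int_0^tj(x,t')\dd t'.
\]
These maps are Lipschitz, they converge to $u_*$, and $\nabla_hy_h\to(\nabla u_*|n_*)$ uniformly. By construction
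\[
(\nabla_hy_hA_h)^T(\nabla_hy_hA_h)=I+2h\widehat T+O(h\epsilon_h).
\]
Hence $h^{-2}W(\nabla_hy_hA_h)=12q_\nu(T)+O(\epsilon_h)$. We have
\[
12q_\nu(m)=4k^4b^2,\qquad q_\sigma(M-M_*)=(\partial_s^2b)^2,\qquad\det M=k_\tau\partial_s^2b.
\]
So \eqref{key} and \eqref{layer} give
\begin{align*}
\lim_h\frac{E_h(y_h)-W_0|\omega|}\ell&=\int_{\partial\omega}\int_0^\infty\bigl(4k^4b^2+(\partial_s^2b)^2-2\alpha\,\partial_s^2b\bigr)\dd s\dd\cH^1\\
&=\gamma\int_{\partial\omega}|k_\tau|^{3/2}\Bigl(\theta^2\int_0^\infty\bigl(4\Phi^2+(\Phi'')^2\bigr)+2\theta\,\Phi'(0)\Bigr)\dd\cH^1.
\end{align*}
Let $\Phi\to\Phi_*$ in $W^{2,2}$ and $\theta\to1$ almost everywhere on $\partial\omega\cap\{k_\tau\ne0\}$. By \eqref{integrals} the bracket tends to $\frac14+\frac34-2=-1$ on this set. A diagonal argument and part (i) complete the proof.
\end{proof}

Proposition \ref{compact} and Theorem \ref{main} immediately give the behavior of global minimizers.

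\begin{corollary}\label{global}
It holds that
\[
\inf E_h=W_0|\omega|+\sqrt h\,\min_\cM\cF+o(\sqrt h).
\]
If $E_h(y_h)\le\inf E_h+o(\sqrt h)$, then up to translations and subsequences $y_h$ converges in $W^{1,2}(\Omega,\R^3)$ to an element of $\cC_M$, where $M$ minimizes $\cF$ on $\cM$.
\end{corollary}

\begin{remark}
Up to a common sign, the eigenvalues of $\bar M$ are $\kappa(1-\nu\sigma)/(1-\nu^2)$ and $\kappa(\sigma-\nu)/(1-\nu^2)$. Thus $\gamma=0$ exactly when $\det\bar M=0$, that is, when the spontaneous curvature is that of a cylinder. In all other cases $\sqrt h$ is the exact rate at which $\inf E_h$ approaches the Kirchhoff minimum.
\end{remark}

\section{Approximation of local minimizers of the edge energy}

We now turn to stable states which need not be global minimizers. As in \cite[Theorem 4.2]{CRS}, existence requires a semicontinuity hypothesis:
\begin{equation}\label{lsc}
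E_h\text{ is sequentially weakly lower semicontinuous on }W^{1,2}(\Omega,\R^3).
\end{equation}
By the results of Ball \cite{Ba}, it holds for example for compressible Mooney--Rivlin materials. We write $\mathrm d_M(y)$ for the distance in $L^2(\Omega,\R^3)$ from $y$ to $\cC_M$. It is invariant under rigid motions of $y$.

\begin{theorem}\label{local}
Assume \eqref{lsc}, and let $M$ be a strict local minimizer of $\cF$ on $\cM$. Then there are $\delta,c>0$ and, for all small $h$, deformations $y_h$ such that
\begin{itemize}
\item[(i)] $y_h\to u_M$ in $W^{1,2}(\Omega,\R^3)$ and $E_h(y_h)=W_0|\omega|+\sqrt h\,\cF(M)+o(\sqrt h)$;
\item[(ii)] $E_h(y)\ge E_h(y_h)$ whenever $\mathrm d_M(y)\le\delta$;
\item[(iii)] $E_h(y)\ge E_h(y_h)+c\sqrt h$ whenever $\mathrm d_M(y)=\delta$.
\end{itemize}
In particular $y_h$ minimizes $E_h$ in an $L^2$-ball around $y_h$ whose radius does not depend on $h$.
\end{theorem}

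\begin{proof}
We use the argument of \cite{KS,CRS}. The function $M'\mapsto\mathrm d_M(u_{M'})$ is continuous on the compact set $\cM$ and vanishes only at $M$. Hence there is $\delta>0$ such that $\cF(M')>\cF(M)$ for all $M'\in\cM\setminus\{M\}$ with $\mathrm d_M(u_{M'})\le\delta$.

The set $\{\mathrm d_M\le\delta\}$ is translation invariant and, by Rellich's theorem, sequentially weakly closed in $W^{1,2}$. By \eqref{lsc} and coercivity, $E_h$ has a minimizer $y_h$ with mean zero on this set. This is (ii). Comparison with a recovery sequence for $u_M$ gives
\begin{equation}\label{limsup}
\limsup_h\frac{E_h(y_h)-W_0|\omega|}{\sqrt h}\le\cF(M).
\end{equation}

Consider any sequence in $\{\mathrm d_M\le\delta\}$ which has mean zero and satisfies \eqref{limsup}. By Proposition \ref{compact} and Theorem \ref{main} (i), each of its subsequences has a further subsequence converging in $W^{1,2}$ to an element of some $\cC_{M'}$, with $\mathrm d_M(u_{M'})\le\delta$ and $\cF(M')\le\cF(M)$. Thus $M'=M$.

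Applied to $y_h$, this proves (i) after composition with suitable rigid motions. It also shows that no sequence in $\{\mathrm d_M=\delta\}$ satisfies \eqref{limsup}, which proves (iii).
\end{proof}

\section{Stable rolling directions in the equibiaxial case}

In this section we assume that $K=\kappa I$. The basic example is the homogeneous bilayer with $B=\chi I$ for $t>0$ and $B=0$ for $t<0$, where $\chi>0$; in this case $\kappa=\frac32(1+\nu)\chi$. The elements of $\cM$ are the matrices $\kappa\,a\otimes a$, where the unit vector $\pm a$ is the direction along which the plate curls. The edge energy becomes
\begin{equation}\label{cubic}
\cF(\kappa\,a\otimes a)=-\gamma\kappa^{3/2}\int_{\partial\omega}|a\cdot\tau|^3\dd\cH^1.
\end{equation}
The stable directions of $\cF$ therefore depend only on the planform, and not on the material or on the layers.

\begin{theorem}\label{rectangle}
Let $\omega=(0,L_1)\times(0,L_2)$ with $L_1>L_2$.
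\begin{itemize}
\item[(i)] It holds that $\inf E_h=W_0|\omega|-2\gamma\kappa^{3/2}L_1\sqrt h+o(\sqrt h)$. Every sequence with $E_h(y_h)\le\inf E_h+o(\sqrt h)$ converges, up to rigid motions, to the spiral $u_{\kappa e_1\otimes e_1}$.
\item[(ii)] If \eqref{lsc} holds, then for small $h$ there are local minimizers of $E_h$ which converge to the cigar $u_{\kappa e_2\otimes e_2}$. Their energy exceeds the minimum by $2\gamma\kappa^{3/2}(L_1-L_2)\sqrt h+o(\sqrt h)$.
\end{itemize}
\end{theorem}

\begin{proof}
For $a=(\cos\phi,\sin\phi)$ the integral in \eqref{cubic} equals $2L_1|\cos\phi|^3+2L_2|\sin\phi|^3$. This function is even and $\pi$-periodic. On $(0,\frac\pi2)$ its derivative is
\[
6\sin\phi\cos\phi\,(L_2\sin\phi-L_1\cos\phi),
\]
which is first negative and then positive. So its only local maxima modulo $\pi$ are $\phi=0$ and $\phi=\frac\pi2$. Both are strict, with values $2L_1$ and $2L_2$. We conclude by Corollary \ref{global} and Theorem \ref{local}.
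\end{proof}

The number of stable states of a convex plate can be arbitrarily large.

\begin{proposition}
Assume \eqref{lsc} and let $\omega$ be a regular polygon with $2n$ sides. Then for small $h$ the energy $E_h$ has at least $n$ local minimizers, no two of which differ by a rigid motion of the deformed plate.
\end{proposition}

\begin{proof}
On each of finitely many intervals covering $[0,\pi]$, the integral in \eqref{cubic} is a linear combination of $\cos\phi$, $\sin\phi$, $\cos3\phi$ and $\sin3\phi$. It is positive, so it is not constant on any interval. Hence it has finitely many maximum points modulo $\pi$, and they are strict. By symmetry it has period $\pi/n$, so there are at least $n$ of them. We apply Theorem \ref{local} to each one. The resulting sequences converge to cylinders with different second fundamental forms.
\end{proof}

\begin{remark}
The edge energy also resolves the other degenerate case $\sigma=-1$, which is the saddle-shaped prestrain of the seed pods studied in \cite{AEKS}. Here $\cM=\{\kappa\,a\otimes a,\,-\kappa\,a^\perp\otimes a^\perp\}$, where $a=(\cos\phi,\sin\phi)$ is fixed by the prestrain. For the rectangle of Theorem \ref{rectangle},
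\[
\cF(-\kappa\,a^\perp\otimes a^\perp)-\cF(\kappa\,a\otimes a)=2\gamma\kappa^{3/2}(L_1-L_2)\bigl(|\cos\phi|^3-|\sin\phi|^3\bigr).
\]
By Corollary \ref{global}, unless $|\cos\phi|=|\sin\phi|$, the ground state curls along the principal direction of the prestrain which is closer to the long side.
\end{remark}

\appendix
\section{}

We prove here the two local estimates used in Proposition \ref{twodim}. The first one replaces the convexity of $W$.

\begin{lemma}\label{convex}
There are $c,C>0$ such that, for all $F\in\mathbb M^{3\times3}$ and all symmetric $T$ with $|T|\le c$,
\[
W(F)\ge D^2W(I)[T,S(F)]-\tfrac12Q_3(T)+c\bigl(\dist(F,SO(3))-|T|\bigr)_+^2-C|T|^3.
\]
\end{lemma}

\begin{proof}
Write $S=S(F)$ and $d=\dist(F,SO(3))$, and let $\delta_0>0$ be small. If $d\le\delta_0$, then $d=|S|$ and $W(F)=W(I+S)\ge\frac12Q_3(S)-C|S|^3$. Therefore
\[
W(F)\ge D^2W(I)[T,S]-\tfrac12Q_3(T)+\mu|S-T|^2-4C|S-T|^3-4C|T|^3.
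\]
If $|T|\le\delta_0$ and $16C\delta_0\le\mu$, the two terms containing $S-T$ add up to at least $\frac\mu2|S-T|^2\ge\frac\mu2(d-|T|)_+^2$. This fixes $\delta_0$.

If $d>\delta_0$ and $|T|\le c$, the right-hand side of the asserted inequality is at most $(Cc/\delta_0+c)d^2$. For small $c$ this is bounded by $W(F)$, by assumption (ii).
\end{proof}

The second one is a quantitative form of the Kirchhoff--Love hypothesis.

\begin{lemma}\label{kinematics}
Let $h$ be small, $h^{2/3}\le\e\le1$ and $x\in\omega_\e$, and let $u,\rho,\zeta$ be as in \eqref{averages}. Then there is a unit vector $n$ such that, with $M=n\cdot D^2u(x)$, the following estimates hold at $x$:
\begin{gather}
|D^2u|\le C\rho,\qquad|\av{\nabla_hy_he_3}-n|\le C\e\rho,\qquad|D^2u-n\otimes M|\le C\zeta,\label{k1}\\
\int_J\bigl|\varphi_\e*\check S_h(\cdot,t)-\av{\check S_h}+tM\bigr|\dd t\le C\zeta,\label{k2}\\
\bigl|\nabla u^T\nabla u-I-2h\av{\check S_h}\bigr|\le C\e^2\rho^2.\label{k3}
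\end{gather}
\end{lemma}

\begin{proof}
Write $F=\nabla_hy_h$ and $\rho=\rho(x)$, and denote by $[\,\cdot\,]$ the mean over $B_\e(x)\times J$. We rescale $B_\e(x)$ to the unit disc and apply Proposition \ref{rigidity} (i) with thickness $h/\e\le h^{1/3}$. This gives $R:B_\e(x)\to SO(3)$ and a constant rotation $\bar R$. Rotating $y_h$ we may assume that $\bar R=I$, and we choose $n=e_3$. Then
\begin{equation}\label{loc}
[\,|F-R|^2]\le Ch^2\rho^2,\qquad[\,|R-I|^2]+[\,|F-I|^2]\le C\e^2\rho^2.
\end{equation}
The first two bounds in \eqref{k1} follow, because $\nabla u$ consists of the first two columns of $\av F$, while $\nabla\varphi_\e$ has mean zero and is bounded by $C\e^{-3}$.

Let $L=\sym(F-I)$. We apply \eqref{biot} to $F$ and to $R^TF$, and note that $R^TF-I=F-R+(R-I)^T(F-R)$. With \eqref{loc} we obtain
\begin{equation}\label{two}
[\,|L-hS_h|\,]\le C\e^2\rho^2,\qquad[\,|L-hS_h-\sym(R-I)|\,]\le Ch\e\rho^2.
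\end{equation}
Since $\nabla u^T\nabla u=I+2\av{\check L}+O(\e^2\rho^2)$, the first estimate gives \eqref{k3}. For $L^\e=\varphi_\e*L$ it also gives, at the point $x$,
\begin{equation}\label{DL}
\int_J|\nabla L^\e|\dd t\le C\zeta,\qquad h\int_J|D^2L^\e|\dd t\le C\Bigl(\frac{h^2}{\e^2}\rho+h\rho^2\Bigr)\le C\zeta,
\end{equation}
where we used $h^2\le\e^3$.

With $\partial_3=h^{-1}\partial_t$, the field $L^\e$ is the symmetric gradient of $v=\varphi_\e*(y_h-(x_1,x_2,ht))$. Hence, for $i,j\in\{1,2\}$ and $l\in\{1,2,3\}$,
\[
\partial_i\partial_jv_l=\partial_iL^\e_{jl}+\partial_jL^\e_{il}-\partial_lL^\e_{ij},\qquad\partial_3\partial_i\partial_jv_3=\partial_i\partial_jL^\e_{33}.
\]
Since $D^2u=\int_JYD^2v\dd t$, the first identity for $l=1,2$ and \eqref{DL} prove the last bound in \eqref{k1}. The second identity shows that $|D^2v_3(x,t)-M|\le C\zeta$ for all $t$. Integrating the first identity for $l=3$ with respect to $t$, we then get
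\[
\bigl|h^{-1}\bigl(\check L^\e(x,t)-\check L^\e(x,t')\bigr)+(t-t')M\bigr|\le C\zeta\quad\text{for all }t,t'\in J.
\]
We multiply by $Y(t')$ and integrate in $t'$, using \eqref{moments}. In the resulting estimate we replace $h^{-1}L$ by $S_h$ with the help of the second inequality in \eqref{two}. The term $\sym(R-I)$ cancels, because it does not depend on $t$. This proves \eqref{k2}.
\end{proof}

\end{document}
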